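\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\re}{\operatorname{Re}}

\title[Critical fluctuations of Hawkes processes]{Critical fluctuations and renormalization for the mean fields of Hawkes processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over bounded time intervals, a large network of nonlinear Hawkes processes has Gaussian fluctuations around its mean-field limit. We study the long-time fluctuations at the critical point where this limit becomes bistable. They depend on the memory exponent $\alpha$ of the kernel, and there are three regimes. For $\alpha>1/2$, the limit solves a stochastic Volterra equation with cubic drift. For $1/3<\alpha\le1/2$ this equation is singular, and we prove that, after a vanishing shift of the parameters, the network converges to its renormalized solution, globally in time and in the whole subcritical range. For $\alpha\le1/3$, a shift of the parameters gives fractional Brownian fluctuations on any prescribed polynomial time scale. The proof rests on a non-perturbative renormalization scheme over independent blocks of time.
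\end{abstract}

\maketitle

\section{Introduction}

A Hawkes process is a point process in which each event changes the rate of later events. The linear model is due to Hawkes \cite{H} and the nonlinear model to Br\'emaud and Massouli\'e \cite{BM}. Both are used in neuroscience, seismology and finance, where fitted models often have power-law memory and lie close to an instability (see e.g.\ \cite{HBB}). We consider the mean-field network
\begin{equation}\label{model}
\begin{aligned}
Z^{N,i}_t&=\int_0^t\int_0^\infty I_{\{z\le\phi(y+w\xi^N_{s-})\}}\,\pi^i(ds\,dz),\qquad 1\le i\le N,\\
\xi^N_t&=\int_{(0,t]}h(t-s)\big(d\overline Z^N_s-\rho\,ds\big),\qquad \overline Z^N_t=\frac1N\sum_{i=1}^NZ^{N,i}_t .
\end{aligned}
\end{equation}
Here the $\pi^i$ are independent Poisson random measures with intensity $ds\,dz$, $\phi$ is the rate function, and the kernel $h$ is a probability density. The parameters $(y,w,\rho)$ describe a network with gain $w$ and external input $y-w\rho$, whose components fired at rate $\rho$ before time $0$.

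Delattre, Fournier and Hoffmann \cite{DFH} obtained the mean-field limit of such networks. Central limit theorems for the mean process $\overline Z^N$ are due to Gao and Zhu \cite{GZ} and to Heesen and Stannat \cite{HS}. Gao, Gao and Zhu \cite{GGZ} proved the central limit theorem and the moderate deviation principle for the mean field $N^{-1}\sum_i\delta_{Z^{N,i}_t}$. In these works the time horizon is fixed, and the fluctuations solve a linearized equation. Long horizons near an instability have been studied mainly for linear rates, by Jaisson and Rosenbaum \cite{JR1,JR2}, Jusselin and Rosenbaum \cite{JuR}, Szymanski and Xu \cite{SX}, and Gao, Wang and Zhu \cite{GWZ1,GWZ2}. The limits found there have an affine structure.

A nonlinear network has a phase transition of another kind. If $\phi$ is a sigmoid, then the mean-field equation acquires two stable equilibria when the gain passes a critical value; see the simulations in \cite{HS}. At that value the linearized equation has no restoring force, and it cannot describe the fluctuations at long times. For the Curie--Weiss model and for mean-field diffusions, the corresponding question was settled by Ellis and Newman \cite{EN} and Dawson \cite{Da}. In this paper we answer it for Hawkes networks, where memory changes the answer.

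Suppose that $h(t)$ decays like $t^{-1-\alpha}$. A formal expansion on the time scale $N^{1/(3\alpha-1)}$ leads to
\begin{equation}\label{formal}
X_t=\frac1{\Gamma(\alpha)}\int_0^t(t-s)^{\alpha-1}\big(dW_s-X_s^3\,ds\big),
\end{equation}
with $W$ a Brownian motion. The stochastic integral has regularity $\alpha-1/2$, so $X^3$ has no meaning when $\alpha\le1/2$. In terms of power counting, \eqref{formal} is the dynamical $\Phi^4_d$ equation with $d=2/\alpha-2$. The values $\alpha=1/2$, $2/5$ and $1/3$ correspond to $d=2$, $3$ and $4$, and the number of divergent terms in the perturbation series is unbounded as $\alpha\downarrow1/3$. We prove the following.
\begin{itemize}
\item For $\alpha>1/2$, the critical network converges to \eqref{formal} (Theorem~\ref{thm:short}).
\item For every $\alpha\in(1/3,1/2]$, equation \eqref{formal} has a global renormalized solution (Theorem~\ref{thm:eq}), and the network converges to it after a vanishing shift of $(y,w,\rho)$ (Theorem~\ref{thm:sing}). The limit depends on $h$ and $\phi$ only through $\alpha$.
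\item For $\alpha\le1/3$, a shift of the parameters gives a fractional Brownian limit on any prescribed polynomial time scale (Theorem~\ref{thm:gauss}).
\end{itemize}

The main result is Theorem~\ref{thm:sing}. Its closest relatives are the convergence of the Ising--Kac model to $\Phi^4_2$, by Mourrat and Weber \cite{MW}, and to $\Phi^4_3$, by Grazieschi, Matetski and Weber \cite{GMW}. We know of no earlier derivation of a renormalized equation from Hawkes processes, nor of a $\Phi^4$-type limit theorem for a jump particle system that covers a whole subcritical range. For the continuum $\Phi^4$ equations, the full subcritical regime is accessible through the theory initiated by Hairer \cite{Ha} and through the flow equation of Duch \cite{Du1,Du2}, with global bounds in \cite{CMW,DGR}. Theorem~\ref{thm:eq} is the expected analogue of these results, and we obtain it along the way. They do not apply directly to \eqref{model}, whose jump noise depends on the solution.

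Our proof uses several known ideas. Effective forces that are analytic in a slow field come from Kupiainen \cite{Ku} (see also \cite{GK}). The subtraction of their relevant local parts, scale by scale, follows \cite{Ku,Du1}. The use of the maximum principle at a coarse scale comes from \cite{CMW,DGR}. What we add is a causal form of the scheme. After a time change, the noise is a Poisson process, and a block of time acts as a random holomorphic map on the memory left by the past. Disjoint blocks give independent maps, and two adjacent blocks are merged by a composition. Cauchy's estimate then replaces the perturbation series, and at most three scalar random walks per scale replace the stochastic estimates on trees.

Section~\ref{sec:main} contains the assumptions and the main results, and Section~\ref{sec:kernel} some estimates for the kernels. The renormalization scheme is developed in Section~\ref{sec:RG}. The theorems are proved in Section~\ref{sec:proofs} and their corollaries in Section~\ref{sec:cor}.

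\section{Main Results}\label{sec:main}

\subsection{Preliminaries}

We work under three assumptions.
\begin{itemize}
\item[(A.1).] $h$ is completely monotone, $h(0)$ and $h'(0)$ are finite, $\int_0^\infty h=1$, and for some $\alpha\in(0,1]$ and $c_h>0$,
$$
1-\int_0^\infty e^{-zt}h(t)\,dt\sim c_hz^\alpha\qquad\text{as }z\downarrow0 .
$$
\item[(A.2).] $\phi:\mathbb R\to(0,\infty)$ is Lipschitz.
\item[(A.3).] $\phi$ is $C^\infty$ near a point $y_*$ at which $\phi'>0$, $\phi''=0$ and $\phi'''<0$.
\end{itemize}
The Omori kernel $h(t)=\alpha(1+t)^{-1-\alpha}$, $0<\alpha<1$, satisfies (A.1). Finite mixtures of exponential densities satisfy it with $\alpha=1$. The logistic function satisfies (A.2) and (A.3).

\subsubsection*{The critical point}
Put $w_*=1/\phi'(y_*)$ and $\rho_*=\phi(y_*)$. The equilibria of the mean-field equation are the zeros of
\begin{equation}\label{F}
F(\xi):=\phi(y+w\xi)-\rho-\xi .
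\end{equation}
At $(y,w,\rho)=(y_*,w_*,\rho_*)$, the origin is a triple zero.

\subsubsection*{Rescaled fluctuations}
Given a time scale $T=T_N\to\infty$, define
\begin{equation}\label{V}
\sigma=\sigma_N:=\frac{T^{\alpha-1/2}}{c_h}\sqrt{\frac{\rho_*}N},\qquad V^N_t:=\frac{\overline Z^N_{Tt}-\rho Tt}{T\sigma}.
\end{equation}
For $\alpha>1/3$, the critical time scale is
\begin{equation}\label{T}
T_N=(c_*N)^{1/(3\alpha-1)},\qquad c_*:=\frac{6c_h^3}{w_*^3\rho_*|\phi'''(y_*)|}.
\end{equation}
We write $K(z)=z^{\alpha-1}/\Gamma(\alpha)$ and $(K*U)_t=\int_0^tK(t-s)U_s\,ds$. In this section $W$ is a standard Brownian motion. Paths in $D([0,\infty),\mathbb R)$ are compared uniformly on compact intervals, and $\Rightarrow$ denotes weak convergence.

\subsection{Main results}

We begin with short memory, where no renormalization is needed.

\begin{thm}[Classical regime]\label{thm:short}
Assume (A.1)--(A.3) with $1/2<\alpha\le1$, and let $T$ be given by \eqref{T}. For $a,b\in\mathbb R$, take
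$$
y=y_*,\qquad w=w_*(1+ac_hT^{-\alpha}),\qquad \rho=\rho_*-b\sqrt{\rho_*/(NT)} .
$$
Then $V^N\Rightarrow\int_0^\cdot X_s\,ds$, where $X$ is the unique continuous solution of
\begin{equation}\label{classical}
X_t=\int_0^tK(t-s)\big(dW_s+(b+aX_s-X_s^3)\,ds\big).
\end{equation}
\end{thm}

The next theorem gives a meaning to this equation when $\alpha\le1/2$.

\begin{thm}[The renormalized equation]\label{thm:eq}
Let $1/3<\alpha\le1/2$. There are constants $C_\delta$, depending only on $\alpha$ and $\delta>0$, with the following property. For $b\in\mathbb R$, let $X^\delta$ solve
\begin{equation}\label{reg}
X^\delta_t=\int_0^tK(\delta+t-s)\big(dW_s+(b+C_\delta X^\delta_s-(X^\delta_s)^3)\,ds\big).
\end{equation}
Then, as $\delta\to0$, the process $\int_0^\cdot X^\delta_s\,ds$ converges in probability to
$$
\mathcal V^b_t=\int_0^tK(t-s)\big(W_s+bs+A^b_s\big)\,ds,\qquad t\ge0,
$$
where $A^b$ is adapted and locally H\"older continuous of some order larger than $1/2$.
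\end{thm}

We can now state the main result of the paper.

\begin{thm}[Singular regime]\label{thm:sing}
Assume (A.1)--(A.3) with $1/3<\alpha\le1/2$, and let $T$ be given by \eqref{T}. There are deterministic parameters $(y_N,w_N,\rho_N)\to(y_*,w_*,\rho_*)$ such that, for every $b\in\mathbb R$, the network with
$$
y=y_N,\qquad w=w_N,\qquad\rho=\rho_N-b\sqrt{\rho_*/(NT)}
$$
satisfies $V^N\Rightarrow\mathcal V^b$.
\end{thm}

From $\alpha=1/3$ downwards, the cubic term disappears from the limit.

\begin{thm}[Gaussian regime]\label{thm:gauss}
Assume (A.1)--(A.3) with $0<\alpha\le1/3$. Let $T_N\to\infty$ with $T_N=O(N^m)$ for some $m<\infty$. There are deterministic parameters $(y_N,w_N,\rho_N)\to(y_*,w_*,\rho_*)$ for which
$$
V^N\Rightarrow\frac1{\Gamma(1+\alpha)}\int_0^\cdot(\cdot-s)^\alpha\,dW_s ,
$$
a Riemann--Liouville fractional Brownian motion of Hurst index $\alpha+1/2$.
\end{thm}

\begin{rmk}
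The shifted parameters and the constants $C_\delta$ come from a fixed point argument and are not explicit. As usual for singular equations, the finite part of $C_\delta$ is a matter of choice. We fix one choice, which serves for all $h$, $\phi$ and $b$. In Theorem~\ref{thm:gauss} the parameters depend on the time scale, and nothing is claimed about $t\to\infty$ at fixed $N$.
\end{rmk}

Two corollaries are proved in Section~\ref{sec:cor}. The first shows that renormalization does not remove the nonlinearity: the response of the limit to the field $b$ follows a cube root.

\begin{cor}[Nonlinear response]\label{cor:resp}
Let $1/3<\alpha\le1/2$. For every $L>0$, $\sup_{t\le L}|b^{-1/3}\mathcal V^b_t-t|\to0$ in probability as $b\to\infty$.
\end{cor}

The second shows that chaos does not propagate to these time scales. All components follow the same random path.

\begin{cor}[Limit of the mean fields]\label{cor:mf}
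Consider the setting of Theorem~\ref{thm:short} with $\alpha<1$, of Theorem~\ref{thm:sing}, or of Theorem~\ref{thm:gauss} with $N=o(T^{2\alpha})$. For every $L>0$,
$$
\sup_{t\le L}\frac1N\sum_{i=1}^N\bigg(\frac{Z^{N,i}_{Tt}-\rho Tt}{T\sigma}-V^N_t\bigg)^2\to0\qquad\text{in probability}.
$$
Hence the rescaled mean field converges to the Dirac mass carried by the limit of $V^N$.
\end{cor}

\section{Some Estimates for the Kernels}\label{sec:kernel}

Let $R^h=\sum_{n\ge1}h^{*n}$ be the resolvent of $h$, and put $R_N(t)=c_hT^{1-\alpha}R^h(Tt)$. We first extend $R_N$ to the complex half-plane.

\begin{lem}\label{lem:R}
Under (A.1), $R_N$ is holomorphic on $\{\re z>0\}$ and $C^1$ up to the boundary. It converges to $K$ locally uniformly on $\{\re z>0\}$, and there is a constant $C$ depending on $h$ such that
$$
|R_N^{(i)}(z)|\le C(\re z+1/T)^{\alpha-1-i},\qquad i=0,1 .
$$
\end{lem}

\begin{proof}
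A nonzero function is a Stieltjes function if and only if its reciprocal is a complete Bernstein function \cite[Theorem 7.3]{SSV}. The Laplace transform $\hat h$ is a Stieltjes function with $\hat h(0)=1$. So $1/\hat h-1$ is a complete Bernstein function, and its reciprocal $\hat R^h$ is a Stieltjes function vanishing at infinity. Thus $R^h$ is the Laplace transform of a positive measure. This measure has finite mass and first moment, since $R^h(0)=h(0)$ and $(R^h)'(0)=h'(0)+h(0)^2$. In particular, $|(R^h)^{(i)}(z)|\le|(R^h)^{(i)}(\re z)|$.

Karamata's Tauberian theorem and the monotone density theorem \cite[Section 1.7]{BGT} give $R^h(t)\sim K(t)/c_h$ as $t\to\infty$. Convexity gives $|(R^h)'(t)|\le2R^h(t/2)/t$. The bounds follow, and the convergence follows from Vitali's theorem.
\end{proof}

Next we record two classical properties of the limiting kernel.

\begin{lem}\label{lem:max}
Let $U=K*H$ on $[0,t]$, with $H$ bounded and measurable.

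(1). If $\alpha<1$ and $\re z\ge0$, then $\big|\int_0^tK(z+t-v)H_v\,dv\big|\le\sqrt2\sup|U|$.

(2). If $M\ge0$ and $UH\le0$ on $\{|U|>M\}$, then $|U|\le M$.
\end{lem}

\begin{proof}
For $\alpha<1$, put $G(z,s)=\frac{\sin\pi\alpha}{\pi}\frac{z^\alpha}{s^\alpha(z+s)}$. Euler's integral gives $K(z+s)=\int_0^sG(z,v)K(s-v)\,dv$. Hence
\begin{equation}\label{memory}
\int_0^tK(z+t-v)H_v\,dv=\int_0^tG(z,t-v)U_v\,dv .
\end{equation}
For $z>0$, $G(z,\cdot)$ is a positive probability density on $(0,\infty)$. Also $|G(z,s)|\le\sqrt2\,G(|z|,s)$ when $\re z\ge0$. This proves (1).

For (2), suppose that the continuous function $U$ has a maximum $U_{t_1}>M$. Let $t_0$ be the last time before $t_1$ at which $U=M$. Since $H\le0$ on $(t_0,t_1)$, \eqref{memory} gives
$$
U_{t_1}\le\int_0^{t_0}G(t_1-t_0,t_0-v)U_v\,dv<U_{t_1},
$$
a contradiction. If $\alpha=1$, we get $U_{t_1}\le U_{t_0}$ directly. The same argument applies to $-U$.
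\end{proof}

Finally, we rewrite \eqref{model} in terms of $R_N$. We may realize the mean process as
$$
N\overline Z^N_t=\Pi\Big(N\int_0^t\phi(y+w\xi^N_s)\,ds\Big),
$$
with $\Pi$ a standard Poisson process. Given $\Pi$, this equation has a unique solution, built jump by jump. Let $\overline M$ be the compensated process of $\overline Z^N$. Then $d\overline Z^N-\rho\,dt=(\xi^N+F(\xi^N))\,dt+d\overline M$, so the definition of $\xi^N$ is equivalent to $\xi^N=R^h*(F(\xi^N)\,dt+d\overline M)$. Put
$$
X^N_t=\frac{\xi^N_{Tt}}\sigma,\qquad F_N(z)=\frac{T^\alpha}{c_h\sigma}F(\sigma z),\qquad W^N_u=\frac{\Pi(NT\rho_*u)-NT\rho_*u}{\sqrt{NT\rho_*}} .
$$
The equation for the mean process becomes
\begin{equation}\label{resc}
\begin{gathered}
X^N_t=\int_{(0,t]}R_N(t-s)\,d\Sigma^N_s,\qquad \Sigma^N_t=\int_0^tF_N(X^N_s)\,ds+W^N_{u(t)},\\
u(t)=\frac1{\rho_*}\int_0^t\phi(y+w\sigma X^N_s)\,ds,
\end{gathered}
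\end{equation}
and
\begin{equation}\label{VN}
V^N=\int_0^\cdot X^N_s\,ds+c_hT^{-\alpha}\Sigma^N=R_N*\Sigma^N+c_hT^{-\alpha}\Sigma^N .
\end{equation}
The process $W^N$ converges weakly to Brownian motion. By the inequalities of Doob and Rosenthal,
\begin{equation}\label{Wmom}
\E\sup_{u\le\mu}|W^N_u|^j\le C_j\mu^{j/2}\qquad\text{for }\mu\ge1/(2T),\ j\ge2 .
\end{equation}

\section{Renormalization over Dyadic Blocks}\label{sec:RG}

In this section $\alpha\le1/2$. We treat a class of equations that contains both \eqref{reg} and the time change of \eqref{resc}. After constructing the block maps, we choose the counterterms, compare two equations, and join the blocks into a global solution.

\subsection{Admissible systems}

Put $\gamma=\frac12-\alpha+4\kappa$, where $\kappa>0$ is small. There are two cases.
\begin{itemize}
\item[(S)] $\alpha>1/3$. Take $\kappa=(3\alpha-1)/40$, $\beta=1-3\gamma>1/2$, $p=3$, $q(z)=-z^3$ and $\lambda=1$.
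\item[(G)] $\alpha\le1/3$. Take $\beta=1/2$, $q=0$ and $0<\lambda\le1$. Take $p=3$ if $\alpha>1/4$, and $p=2$ otherwise.
\end{itemize}
We require
\begin{equation}\label{exp}
(p-1)\gamma+\kappa<1-\beta\le p\gamma .
\end{equation}
This holds in case (S), and it holds in case (G) for all small $\kappa$.

The letters $\mu,\nu,\eps$ denote numbers of the form $2^{-j}$. A \emph{block} of length $\mu$ is an interval $[l\mu,(l+1)\mu]$, $l\in\mathbb N$. All block lengths lie between a microscopic length $\eps$ and a fixed length $\mu_0$. The constants $C$ in this section depend only on $\alpha$ and $\kappa$, and not on $\mu_0$. We take $\mu_0$ small in terms of finitely many of them, so that $\mu_0$ also depends only on $\alpha$ and $\kappa$. The supremum norm of a path is written $\|\cdot\|$, and $\eta:=\eps^{2\kappa}$.

Let $\mathcal P$ be the compact convex set of families $P=(P_\nu)_{\eps\le\nu\le\mu_0}$ of real polynomials $P_\nu(z)=\sum_{k<p}P_{\nu,k}z^k$ with
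\begin{equation}\label{box}
|P_{\nu,k}|\le\lambda\nu^{\beta+\kappa-1}(3\nu)^{k\gamma}.
\end{equation}
These are the counterterms. A \emph{system} consists of $\eps$, $\lambda$ and the following data.
\begin{itemize}
\item[(B.1).] A kernel $R$, holomorphic on $\{\re z>0\}$, $C^1$ up to the boundary and real on the real axis, with $|R^{(i)}(z)|\le2(\re z+\eps)^{\alpha-1-i-\kappa}$ for $0\le\re z\le1$ and $i=0,1$.
\item[(B.2).] A L\'evy process $W$ with $\E\sup_{u\le\mu}|W_u|^j\le C_j\mu^{j/2}$ for $\mu\ge\eps$ and $j\ge2$.
\item[(B.3).] For each $P\in\mathcal P$, holomorphic functions $f,g$ on $\{|z|<3\eps^{-\gamma}\}$, real on the real axis and continuous in $P$ for the supremum norm, such that $|g|\le\eta$ and
$$
f=q-\sum_\nu P_\nu+f^\circ,\qquad |f^\circ|\le\lambda\eps^{\beta+\kappa-1},\qquad f^\circ(z)=O(z^3)\text{ at }0 .
$$
\end{itemize}
A sequence of systems is \emph{convergent} if $\eps\to0$, $R\to K$ locally uniformly on $\{\re z>0\}$, $W$ converges weakly to standard Brownian motion, the $C_j$ are uniform, and, in case (G), $\lambda\to0$. We omit the index of the sequence.

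The equation with \emph{input} $\varphi$ is
\begin{equation}\label{eq}
\begin{gathered}
X_u=\varphi(\tau_u)+\int_{(0,u]}R(\tau_u-\tau_v)\,d(A+W)_v,\\
A_u=\int_0^uf(X_v)\,dv,\qquad\tau_u=\int_0^u(1+g(X_v))\,dv .
\end{gathered}
\end{equation}
We call $A$ the \emph{drift} and $\tau$ the \emph{clock}. The \emph{memory} of a solution on $[0,\mu]$ is
$$
\Psi(z)=\int_{(0,\mu]}R(z+\tau_\mu-\tau_v)\,d(A+W)_v .
$$
To continue the solution beyond $\mu$, one solves \eqref{eq} again, with the shifted noise and the input $\varphi(\tau_\mu+\cdot)+\Psi$.

All these integrals are defined pathwise by integration by parts. If $|\tau'-1|\le\eta$, $\Sigma_0=0$, $\re z\ge0$ and $\re z+2u\le1$, then (B.1) gives
\begin{equation}\label{ibp}
\Big|\int_{(0,u]}R(z+\tau_u-\tau_v)\,d\Sigma_v\Big|\le C(\re z+\eps)^{\alpha-1-\kappa}\|\Sigma\| .
\end{equation}

Inputs are defined on the triangle $\mathbb S_\mu=\{z:|\operatorname{Im}z|\le\re z\le2\mu\}$. Consider the continuous functions on $\mathbb S_\mu$ that are holomorphic in its interior, with the norm
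$$
\|\varphi\|_\mu=\sup_{z\in\mathbb S_\mu}(\re z+\eps)^\gamma|\varphi(z)| .
$$
Let $B_\mu$ be the open unit ball of this separable Banach space. It contains the constants $z$ with $|z|<(3\mu)^{-\gamma}$. The following lemma says that a shift moves an input strictly inside the ball. Put $\theta=(6/7)^\gamma$ and $\theta_1=(1+\theta)/2$.

\begin{lem}\label{lem:shift}
Let $\varphi\in B_\mu$, $\eps\le\nu\le s\le\mu-\nu$ and $|t-s|\le\eta s$. Then $\|\varphi(t+\cdot)\|_\nu\le\theta$. On $t+\mathbb S_\nu$ we have $|\varphi|\le Cs^{-\gamma}$ and $|\varphi'|\le Cs^{-1-\gamma}$. In particular, $\|\varphi(t+\cdot)-\varphi(s+\cdot)\|_\nu\le C\eta$.
\end{lem}

\begin{proof}
The set $t+\mathbb S_\nu$ lies in $\mathbb S_\mu$, at distance at least $s/C$ from the boundary. For $0\le x\le2\nu$ we have $(x+\eps)/(x+\eps+\re t)\le6/7$. The bound on $\varphi'$ is Cauchy's estimate.
\end{proof}

We shall often use another form of Cauchy's estimate: a holomorphic map on $B_\mu$ that is bounded by $m$ is $Cm$-Lipschitz on $\theta_1B_\mu$.

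\subsection{Block maps}

Fix $P\in\mathcal P$. For a block $I$ of length $\mu$, let $W_I$ be the path of increments of $W$ on $I$, and put
$$
\widehat W_I=W_I\cdot\min\big(1,\mu^{1/2-\kappa}/\|W_I\|\big).
$$
By induction on the length, we define maps $\tau_I,\Psi_I,\Delta_I,\widetilde A_I,A_I$ on $B_\mu$. Apart from $\Psi_I$, their values are paths on $[0,\mu]$ that start at $0$. The concatenation of two such paths is written $\oplus$.

\emph{Shortest blocks.} If $|I|=\eps$, solve \eqref{eq} with noise $\widehat W_I$. Let $\tau_I[\varphi]$, $\widetilde A_I[\varphi]$ and $\Psi_I[\varphi]$ be the clock, drift and memory, and put
$$
\Delta_I[\varphi]=\int_0^\cdot\big(f(X_v)-f(\varphi(v))\big)\,dv .
$$

\emph{Merging.} If $I$ has halves $I_1,I_2$ of length $\mu$, and $\varphi\in B_{2\mu}$, put
$$
\varphi^+=\varphi\big(\tau_{I_1}[\varphi](\mu)+\cdot\big),\qquad\varphi^{++}=\varphi^++\Psi_{I_1}[\varphi],
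$$
and
\begin{align}
\tau_I[\varphi]&=\tau_{I_1}[\varphi]\oplus\tau_{I_2}[\varphi^{++}]=:\tau,\nonumber\\
\Psi_I[\varphi](z)&=\Psi_{I_2}[\varphi^{++}](z)+\int_{(0,\mu]}R(z+\tau_{2\mu}-\tau_v)\,d\big(A_{I_1}[\varphi]+\widehat W_{I_1}\big)_v,\label{Psi}\\
\Delta_I[\varphi]&=0\oplus\big(A_{I_2}[\varphi^{++}]-A_{I_2}[\varphi^+]\big),\label{Delta}\\
\widetilde A_I[\varphi]&=\big(\widetilde A_{I_1}[\varphi]\oplus\widetilde A_{I_2}[\varphi^+]\big)+\Delta_I[\varphi].\label{Atilde}
\end{align}
Thus $\Delta_I$ measures the effect of the memory of the first half on the drift of the second.

\emph{Cut-off.} For a block $J$, let $D_{J,k}$ be the coefficient of $z^k$ in the Taylor series at $0$ of $z\mapsto\Delta_J[z](|J|)$, where the input is the constant $z$. If $|I|=\mu$ and $J_0,J_1,\dots$ are the successive blocks of length $\nu$ in $I$, put
\begin{equation}\label{Q}
Q_{I,\nu}=\max_{k<p}\ \max_{l<\mu/\nu}\ \nu^{-k\gamma}\Big|\sum_{i\le l}(D_{J_i,k}-\nu P_{\nu,k})\Big|,\qquad Q_I=\frac1{\lambda\mu^\beta}\sum_{\nu\le\mu}Q_{I,\nu}.
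\end{equation}
Finally, set $A_I=\chi_I\widetilde A_I$, where $\chi_I=1/\max(1,\mu^{-\kappa/2}Q_I)$.

To estimate $\widetilde A_I$, we unfold \eqref{Atilde}. Take $I=[0,\mu]$ and $\varphi\in B_\mu$, and let $s_J$ be the left endpoint of a block $J\subset I$. Put $t_I=0$. If $J$ has halves $J_1,J_2$, put $t_{J_1}=t_J$ and $t_{J_2}=t_J+\tau_{J_1}[\varphi(t_J+\cdot)](|J_1|)$. All clocks satisfy $|\tau'-1|\le\eta$, so
\begin{equation}\label{tJ}
|(t_J-t_{J'})-(s_J-s_{J'})|\le\eta(s_J-s_{J'})\qquad\text{for }J\subset J'\subset I .
\end{equation}
On each shortest block $J$, put $\widetilde\varphi(v)=\varphi(t_J+v-s_J)$. By \eqref{tJ} and Cauchy's estimate,
\begin{equation}\label{phit}
|\widetilde\varphi(v)|\le C(v+\eps)^{-\gamma},\qquad|\widetilde\varphi(v)-\varphi(v)|\le C\eta(v+\eps)^{-\gamma}.
\end{equation}
Regard the paths $\Delta_J[\cdot]$ as paths on $I$ that are constant before and after $J$. Then
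\begin{equation}\label{unfold}
\widetilde A_I[\varphi]=\int_0^\cdot(q+f^\circ)(\widetilde\varphi)\,dv-\sum_{\nu>\mu}\int_0^\cdot P_\nu(\widetilde\varphi)\,dv+\sum_{\nu\le\mu}\mathcal E_\nu,
\end{equation}
where
$$
\mathcal E_\nu=\sum_{J\subset I,\,|J|=\nu}\Delta_J[\varphi(t_J+\cdot)]-\int_0^\cdot P_\nu(\widetilde\varphi)\,dv .
$$

The next lemma bounds the contribution of one scale. It is deterministic, and we state it for general data because it will also be applied to differences.

\begin{lem}\label{lem:level}
Let $\Delta_{J_l}$, $0\le l<\mu/\nu$, be any holomorphic path-valued maps on $B_\nu$, bounded by numbers $m_l$. Let $P_\nu$ be any polynomial of degree less than $p$ with $|P_{\nu,k}|\le m\nu^{-1}(3\nu)^{k\gamma}$. Let $t_J$ be any numbers with $t_I=0$ and \eqref{tJ}. Then, for $\varphi\in B_\mu$,
$$
\|\mathcal E_\nu\|\le C\Big(Q_{I,\nu}+\max_lm_l+\sum_l(l+1)^{\beta-1}(m_l+m)\Big).
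$$
\end{lem}

\begin{proof}
By \eqref{phit} and $(p-1)\gamma<1/2$, any single block $J_l$, or part of one, contributes at most $C(m_l+m)$. It therefore suffices to sum over complete blocks with $l\ge l_0$, where $l_0$ is a large constant.

Write $t_l=t_{J_l}$ and $z_l=\varphi(t_l)$. Lemma~\ref{lem:shift} gives
$$
|z_l|\le C\nu^{-\gamma}l^{-\gamma},\qquad|\varphi-z_l|\le C\nu^{-\gamma}l^{-1-\gamma}\quad\text{on }t_l+\mathbb S_\nu .
$$
By \eqref{tJ}, the second bound also holds for $\widetilde\varphi-z_l$ on $J_l$. For $l\ge l_0$, both $\varphi(t_l+\cdot)$ and the constant $z_l$ lie in $\frac12B_\nu$. We replace the former by the latter and expand in $z_l$ to order $p-1$. The contribution of $J_l$ is then
$$
\sum_{k<p}(D_{J_l,k}-\nu P_{\nu,k})z_l^k+O\big((m_l+m)(l^{-1-\gamma}+l^{-p\gamma})\big).
$$
By \eqref{exp}, the error term is $O((m_l+m)l^{\beta-1})$.

The main terms are summed by parts. Suppose that $l+1=j2^i$ with $j$ odd. Then $J_l$ and $J_{l+1}$ lie in a common block of length $2^{i+1}\nu$, so $|t_{l+1}-t_l|\le C2^i\nu$ by \eqref{tJ}. Lemma~\ref{lem:shift} gives
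$$
\sum_{l\ge l_0}|z_{l+1}-z_l|\le C\nu^{-\gamma}\sum_{i\ge0}\sum_{j\ge1}2^i(j2^i)^{-1-\gamma}\le C\nu^{-\gamma}.
$$
Hence the supremum and the total variation of $l\mapsto z_l^k$ are at most $C\nu^{-k\gamma}$. All partial sums of the main terms are therefore bounded by $CQ_{I,\nu}$.
\end{proof}

We can now carry out the induction on the length.

\begin{prop}\label{prop:block}
Let $P\in\mathcal P$ and $|I|=\mu$. The block maps are well defined, are holomorphic on $B_\mu$, depend on the noise only through $W_I$, and are jointly continuous in $(P,\varphi)$. For every realization of the noise, every $\varphi\in B_\mu$ and $0\le x=\re z\le1/2$,
\begin{align}
|\Psi_I[\varphi](z)|&\le C\big(\mu\wedge(x+\eps)\big)^{2\kappa}(x+\eps)^{-\gamma},\label{b1}\\
\|\Delta_I[\varphi]\|&\le C\lambda\mu^{\beta+2\kappa}\le\lambda\mu^{\beta+\kappa},\label{b2}\\
\Big\|\widetilde A_I[\varphi]-\int_0^\cdot q(\varphi)\,dv\Big\|&\le C\lambda\mu^\beta(\mu^\kappa+Q_I),\label{b3}\\
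\|A_I[\varphi]\|&\le3\lambda\mu^\beta.\label{b4}
\end{align}
\end{prop}

\begin{proof}
First let $\mu=\eps$. By (B.3), \eqref{box} and \eqref{exp}, we have $|f|\le C\lambda\eps^{\beta-1}$. The right-hand side of \eqref{eq}, with noise $\widehat W_I$, is a holomorphic function $\mathcal T(X)$ of the bounded path $X$ on the ball $\|X\|<3\eps^{-\gamma}$. By \eqref{ibp} and Cauchy's estimate for $\varphi$,
$$
\|\mathcal T(X)-\varphi\|\le C\eta\eps^{-\gamma}+C\eps^{\alpha-1-\kappa}\eps^{1/2-\kappa}\le C\eps^{2\kappa-\gamma}.
$$
So $\mathcal T$ maps the ball $\|X\|\le2\eps^{-\gamma}$ into itself, with Lipschitz constant $C\eps^{2\kappa}<1/2$. Its fixed point is holomorphic in $\varphi$ and continuous in $(P,\varphi)$. We get \eqref{b1} from \eqref{ibp}, and \eqref{b2} from the bound $|f'(z)|\le C\lambda\eps^{\beta-1+\gamma}$ for $|z|\le2\eps^{-\gamma}$.

Next let $\mu>\eps$, and assume the proposition for shorter blocks. By Lemma~\ref{lem:shift} and \eqref{b1}, both $\varphi^+$ and $\varphi^{++}$ lie in $\theta_1B_{\mu/2}$, at distance at most $C\mu^{2\kappa}$ from each other. So the maps are well defined and have the stated regularity. The bound \eqref{b2} follows from \eqref{b4} for $I_2$ and Cauchy's estimate. By \eqref{b4}, $\|A_J+\widehat W_J\|\le2|J|^{1/2-\kappa}$ for all shorter blocks $J$. Iterating \eqref{Psi} and using \eqref{ibp}, we obtain
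$$
|\Psi_I[\varphi](z)|\le C\sum_{\eps\le\nu\le\mu}(x+\nu)^{\alpha-1-\kappa}\nu^{1/2-\kappa}.
$$
Since $\alpha-\frac12-2\kappa=2\kappa-\gamma<0$, this gives \eqref{b1}, with a constant that does not depend on the step of the induction.

It remains to prove \eqref{b3} and \eqref{b4}, for $\mu\ge\eps$. We use \eqref{unfold}. The Schwarz lemma, \eqref{phit} and $3\gamma\ge1-\beta$ give
$$
|f^\circ(\widetilde\varphi(v))|\le C\lambda\eps^{\beta+\kappa-1}\Big(\frac\eps{v+\eps}\Big)^{3\gamma}\le C\lambda\eps^\kappa v^{\beta-1}.
$$
Also $|q(\widetilde\varphi)-q(\varphi)|\le C\lambda\eta v^{\beta-1}$. Hence
\begin{equation}\label{bare}
\int_0^\mu|(q+f^\circ)(\widetilde\varphi)-q(\varphi)|\,dv\le C\lambda\eps^\kappa\mu^\beta .
\end{equation}
By \eqref{box} and \eqref{exp},
\begin{equation}\label{upper}
\sum_{\nu>\mu}\int_0^\mu|P_\nu(\widetilde\varphi)|\,dv\le C\lambda\mu^{\beta+\kappa}\sum_{\nu>\mu}\sum_{k<p}\Big(\frac\mu\nu\Big)^{1-\beta-\kappa-k\gamma}\le C\lambda\mu^{\beta+\kappa}.
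\end{equation}
Lemma~\ref{lem:level} with $m_l=m=\lambda\nu^{\beta+\kappa}$ gives
\begin{equation}\label{Enu}
\|\mathcal E_\nu\|\le C(Q_{I,\nu}+\lambda\nu^\kappa\mu^\beta).
\end{equation}
Summing over $\nu$ proves \eqref{b3}. Finally, $\int_0^\mu|q(\varphi)|\,dv\le2\lambda\mu^\beta$ and $\chi_IQ_I\le\mu^{\kappa/2}$. Therefore $\|A_I[\varphi]\|\le(2+C\mu^{\kappa/2})\lambda\mu^\beta$, which gives \eqref{b4}.
\end{proof}

A block $I$ of length $\mu$ is \emph{regular} if $\|W_I\|\le\mu^{1/2-\kappa}$ and $Q_I\le\mu^{\kappa/2}$. On such a block, $\widehat W_I=W_I$ and $A_I=\widetilde A_I$. If $I$ and its halves are regular, then \eqref{Delta} and \eqref{Atilde} give $A_I[\varphi]=A_{I_1}[\varphi]\oplus A_{I_2}[\varphi^{++}]$. This is the rule for continuing a solution, so induction yields the following.

\begin{lem}\label{lem:exact}
Suppose that $I$ and all blocks contained in it are regular, and that $\varphi\in B_{|I|}$ is real on the real axis. Then \eqref{eq} has a real solution on $I$ with $|X|\le2\eps^{-\gamma}$, whose drift, clock and memory are $A_I[\varphi]$, $\tau_I[\varphi]$ and $\Psi_I[\varphi]$. The drift oscillates by at most $6\lambda|J|^\beta$ on every block $J\subset I$.
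\end{lem}

\subsection{Choice of the counterterms}

We say that $P$ is \emph{tuned} if $\E D_{J,k}=\nu P_{\nu,k}$ for every block $J$ of length $\nu$ and every $k<p$. For such $P$, the sums in \eqref{Q} are centered random walks.

\begin{prop}\label{prop:tune}
Every system has a tuned $P\in\mathcal P$. For such $P$, all $|I|=\mu\ge\nu$ and all $j\ge2$,
\begin{equation}\label{Qmom}
\|Q_{I,\nu}\|_{L^j}\le C_j'\lambda\nu^\kappa\mu^\beta,\qquad\PP(I\text{ is not regular})\le C_j'\mu^j,
\end{equation}
where $C_j'$ depends only on $j$, $\alpha$, $\kappa$ and the constants in (B.2). If $g=f^\circ=0$ and $W$ is symmetric, then every $P_\nu$ can be taken linear and odd.
\end{prop}

\begin{proof}
The coefficients $D_{J,k}$ are real and continuous in $P$. By \eqref{b2} and Cauchy's estimate, $|D_{J,k}|\le\lambda\nu^{\beta+\kappa}(3\nu)^{k\gamma}$. Hence $P\mapsto(\nu^{-1}\E D_{J,k})_{\nu,k}$ is a continuous map of $\mathcal P$ into itself. Brouwer's theorem gives a fixed point.

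At a fixed point, the summands in \eqref{Q} are independent, centered and bounded. The inequalities of Doob and Burkholder give
$$
\|Q_{I,\nu}\|_{L^j}\le C_j'\lambda\nu^{\beta+\kappa}(\mu/\nu)^{1/2}\le C_j'\lambda\nu^\kappa\mu^\beta,
$$
because $\beta\ge1/2$. So $\|Q_I\|_{L^j}\le CC_j'\mu^\kappa$ for every $j$. Markov's inequality and (B.2) give the second bound in \eqref{Qmom}.

For the last claim, let all $P_\nu$ be odd. Changing $(W,\varphi)$ into $(-W,-\varphi)$ changes the sign of $\Psi_I$, $\Delta_I$ and $A_I$, and leaves $Q_I$ unchanged. So $\E D_{J,k}=0$ for even $k$, and Brouwer's theorem applies to the odd elements of $\mathcal P$.
\end{proof}

From now on, every system carries a tuned $P$.

\subsection{Comparison of two systems}

Consider two convergent sequences in case (S), and mark the second by $\sharp$. We assume that they are \emph{coupled} in the following sense: $W-W^\sharp\to0$ locally uniformly in probability, and for every $\mu$ the pairs $(W_I,W^\sharp_I)$, $|I|=\mu$, are i.i.d.\ from some index on.

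Put $\bar\eps=\eps\vee\eps^\sharp$. Let $\overline B_\mu$ be the open unit ball for the norm defined with $\bar\eps$ in place of $\eps$. It is contained in both $B_\mu$ and $B^\sharp_\mu$. Put $\overline\Psi_I[\varphi]=\Psi_I[\varphi](\bar\eps+\cdot)$, and define $\overline\Psi{}^\sharp_I$ likewise. By \eqref{b1},
\begin{equation}\label{bar}
|\overline\Psi_I[\varphi](z)|\le C\mu^{2\kappa}(\re z+\bar\eps)^{-\gamma},\qquad\|\Psi_I[\varphi]-\overline\Psi_I[\varphi]\|_\mu\le C\bar\eps^{\,\kappa}.
\end{equation}
For the second bound, use \eqref{b1} directly when $\re z\le\bar\eps^{1/2}$, and Cauchy's estimate otherwise. Define
\begin{align*}
d_I&=\mu^{-\beta}\sup_{\varphi\in\overline B_\mu}\|A_I[\varphi]-A_I^\sharp[\varphi]\|,\\
e_I&=\sup_{\varphi\in\overline B_\mu}\ \sup_{z\in\mathbb S_{1/8}}(\re z+\bar\eps)^\gamma\big|\overline\Psi_I[\varphi](z)-\overline\Psi{}^\sharp_I[\varphi](z)\big| .
\end{align*}
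The following proposition is the source of universality.

\begin{prop}\label{prop:comp}
For every fixed block $I$, $d_I\to0$ and $e_I\to0$ in $L^2$.
\end{prop}

\begin{proof}
For $|I|=\mu$, put $d(\mu)=\limsup\|d_I\|_{L^2}$ and $e(\mu)=\limsup\|e_I\|_{L^2}$. Put $d=\sup_{\mu\le\mu_0}d(\mu)$. We know that $d\le6$ and $e(\mu)\le C\mu^{2\kappa}$, and we shall show that $d\le C\mu_0^{\kappa/2}d$. Below, $o(1)$ denotes a term that tends to $0$ in $L^2$ uniformly in $\varphi$, for fixed block lengths.

\emph{Step 1: the memory.} Let $I$ have halves $I_1,I_2$ of length $\mu$. Let $\varphi\in\overline B_{2\mu}$ and $\psi=\varphi(\mu+\cdot)$. By Lemma~\ref{lem:shift} and \eqref{bar}, we may replace $\varphi^+$ by $\psi$ and $\varphi^{++}$ by $\psi+\overline\Psi_{I_1}[\varphi]$ in \eqref{Psi} and \eqref{Delta}, at a cost $o(1)$. The same holds for the second system. The new inputs lie in $\theta_1\overline B_\mu$.

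In the integral in \eqref{Psi}, both kernels and their derivatives converge uniformly to those of $K$, both clocks have $\tau'\to1$, and $\widehat W_{I_1}-\widehat W^\sharp_{I_1}=o(1)$. By integration by parts, the two integrals differ by at most $C(\re z+\mu)^{\alpha-1-\kappa}\mu^\beta d_{I_1}+o(1)$. Applying Cauchy's estimate to $\overline\Psi{}^\sharp_{I_2}$, we get
$$
e_I\le e_{I_2}+C\mu^{2\kappa}(e_{I_1}+d_{I_1})+o(1).
$$
Hence $e(2\mu)\le(1+C\mu^{2\kappa})e(\mu)+C\mu^{2\kappa}d$. Since $e(\mu)\to0$ as $\mu\to0$, iteration gives
\begin{equation}\label{ebound}
e(\mu)\le C\mu^{2\kappa}d .
\end{equation}

\emph{Step 2: the increments.} On the second half of $I$, up to $o(1)$, $\Delta_I[\varphi]-\Delta_I^\sharp[\varphi]$ equals
\begin{multline*}
(A_{I_2}-A^\sharp_{I_2})\big[\psi+\overline\Psi_{I_1}[\varphi]\big]-(A_{I_2}-A^\sharp_{I_2})[\psi]\\
+A^\sharp_{I_2}\big[\psi+\overline\Psi_{I_1}[\varphi]\big]-A^\sharp_{I_2}\big[\psi+\overline\Psi{}^\sharp_{I_1}[\varphi]\big].
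\end{multline*}
By Cauchy's estimate, this is at most $C\mu^\beta(\mu^{2\kappa}d_{I_2}+e_{I_1})$. For $|J|=\nu$, let $m_J$ be the supremum of $\|\Delta_J-\Delta_J^\sharp\|$ over $\overline B_\nu$. Then \eqref{ebound} gives
\begin{equation}\label{mJ}
\limsup\|m_J\|_{L^2}\le C\nu^{\beta+2\kappa}d .
\end{equation}
Also $|D_{J,k}-D^\sharp_{J,k}|\le m_J(3\nu)^{k\gamma}$. As both systems are tuned,
\begin{equation}\label{Pdiff}
|P_{\nu,k}-P^\sharp_{\nu,k}|\le\nu^{-1}(3\nu)^{k\gamma}\,\E m_J .
\end{equation}

\emph{Step 3: the drift.} Now let $|I|=\mu$, and subtract the two expansions \eqref{unfold}. By \eqref{bare}, the first terms differ by $o(1)$. By \eqref{phit}, \eqref{mJ}, \eqref{Pdiff} and the computation in \eqref{upper}, the second terms differ by at most $C\mu^{\beta+\kappa}d+o(1)$.

Fix $\nu_1\le\mu$. By \eqref{Enu} and \eqref{Qmom}, the scales $\nu<\nu_1$ contribute $O(\nu_1^\kappa\mu^\beta)$ in $L^2$ to $\widetilde A_I$ and to $\mu^\beta Q_I$, in each system and uniformly along the sequence. For each of the finitely many $\nu\in[\nu_1,\mu]$, Lemma~\ref{lem:shift} and \eqref{phit} allow us to replace $t_J$ by $s_J$ in $\mathcal E_\nu$ and $\mathcal E^\sharp_\nu$, at a cost $o(1)$. We then apply Lemma~\ref{lem:level}, with $\bar\eps$ in place of $\eps$, to $\Delta_J-\Delta_J^\sharp$ and $P_\nu-P_\nu^\sharp$.

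The corresponding sums in \eqref{Q} have i.i.d.\ centered summands. So their normalized maximum, which also bounds $|Q_{I,\nu}-Q^\sharp_{I,\nu}|$, has $L^2$ norm at most $C(\mu/\nu)^{1/2}\|m_J\|_{L^2}$. The same bound holds for $\max_Jm_J$. The last sum in Lemma~\ref{lem:level} has $L^2$ norm at most $C(\mu/\nu)^\beta\|m_J\|_{L^2}$. We use \eqref{mJ} and $\beta\ge1/2$, sum over $\nu$, and let $\nu_1\to0$. This gives
$$
\limsup\Big\|\sup_{\varphi\in\overline B_\mu}\|\widetilde A_I[\varphi]-\widetilde A^\sharp_I[\varphi]\|+\mu^\beta|Q_I-Q_I^\sharp|\Big\|_{L^2}\le C\mu^{\beta+\kappa}d .
$$

\emph{Step 4: the cut-off.} If $\chi_I\le\chi_I^\sharp$, then by \eqref{b4}
$$
\|A_I-A_I^\sharp\|\le\|\widetilde A_I-\widetilde A_I^\sharp\|+\Big(1-\frac{\chi_I}{\chi^\sharp_I}\Big)\|A_I^\sharp\|\le\|\widetilde A_I-\widetilde A_I^\sharp\|+3\mu^{\beta-\kappa/2}|Q_I-Q_I^\sharp| .
$$
The other case is symmetric. Hence $d(\mu)\le C\mu^{\kappa/2}d$ for every $\mu\le\mu_0$. As $\mu_0$ is small, $d=0$. Then $e(\mu)=0$ by \eqref{ebound}.
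\end{proof}

\subsection{Global solutions}

Fix an integer $L\ge1$ and a convergent sequence of systems. Let $\Omega_\mu$ be the event that all blocks in $[0,L]$ of length at most $\mu$ are regular, and that
$$
|W_u-W_v|\le\mu^{-\kappa}(|u-v|+\mu)^{1/2-\kappa}\qquad\text{for }u,v\in[0,L].
$$
By \eqref{Qmom} and the H\"older continuity of Brownian motion,
\begin{equation}\label{Omega}
\lim_{\mu\to0}\limsup\PP(\Omega_\mu^c)=0 .
\end{equation}
We now join the blocks of length $\mu$. The sign of the cubic term keeps their inputs inside the ball.

\begin{prop}\label{prop:global}
Fix $\mu\le\mu_0$ and put $r=\mu^{-\gamma}$. Let $|b|\le10^{-4}r^3$ in case (S), and $b=0$ in case (G).

(1). From some deterministic index on, on $\Omega_\mu$, equation \eqref{eq} with input $\varphi(z)=b\int_0^zR$ has a real solution on $[0,L]$ with $|X|\le2\eps^{-\gamma}$. Its drift oscillates by at most $6\lambda\nu^\beta$ on every block of length $\nu\le\mu$.

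(2). For two coupled sequences in case (S), $\|A-A^\sharp\|\,I_{\Omega_\mu\cap\Omega_\mu^\sharp}\to0$ in probability.
\end{prop}

\begin{proof}
(1). Put $u_k=k\mu$ and $I_k=[u_k,u_{k+1}]$. Suppose that the solution has been constructed on $[0,u_k]$ by Lemma~\ref{lem:exact}, with inputs $\varphi_0,\dots,\varphi_{k-1}$. The next input is
$$
\varphi_k=\Psi_{I_{k-1}}[\varphi_{k-1}]+\zeta_k,
$$
where $\zeta_k$ collects the original input and the memory of $[0,u_{k-1}]$. For $k=0$ we set $\Psi_{I_{-1}}=0$ and $u_{-1}=0$. On $\Omega_\mu$, the paths $A$ and $W$ are bounded by a constant depending on $\mu$ and $L$. So the convergence of the kernel and of the clock gives
\begin{equation}\label{zeta}
\zeta_k(z)=b\int_0^{u_k+z}K+\int_{(0,u_{k-1}]}K(z+u_k-v)\,d(A+W)_v+o(1),
\end{equation}
uniformly on $\mathbb S_\mu$ and on $\Omega_\mu$. We show by induction that $|\zeta_k|\le r/8$ on $\mathbb S_\mu$. By \eqref{b1}, this implies $\varphi_k\in\frac12B_\mu$, so that the construction continues.

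Integrate by parts against $W_v-W_{u_k}$. The noise term in \eqref{zeta} is then at most $C\mu^{\alpha-1/2-2\kappa}=C\mu^{2\kappa}r$. In case (G) the drift term is $O(\lambda)=o(1)$, and the claim follows.

In case (S), let $\bar A$ be the linear interpolation of $A$ at the points $u_l$. Since $\mu^{\beta-1}=r^3$, we have $|\bar A'|\le3r^3$ and $|A-\bar A|\le6\mu r^3$. Put
$$
U=K*(b+\bar A')\quad\text{on }[0,u_k],\qquad\Phi_l(z)=\int_0^{u_l}K(z+u_l-v)(b+\bar A'_v)\,dv .
$$
Note that $\mu^\alpha r^3=\mu^{3\alpha-1-8\kappa}r\le\mu^{2\kappa}r$. In \eqref{zeta}, we replace $A$ by $\bar A$, add the integral over the last block, and remove $b\int_0^zK$. Each of these changes costs $O(\mu^\alpha r^3)$. Hence
\begin{equation}\label{zetaPhi}
|\zeta_l-\Phi_l|\le C\mu^{2\kappa}r\quad\text{on }\mathbb S_\mu,\qquad l\le k .
\end{equation}

Let $l<k$, $u\in I_l$ and $v\in[0,\mu]$. Since $|b+\bar A'|\le4r^3$, we have $|\Phi_l(v)-U_u|\le C\mu^\alpha r^3$. By \eqref{zetaPhi}, \eqref{b1} and the induction hypothesis,
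$$
|U_u|\le r,\qquad|\varphi_l(v)-U_u|\le C\mu^{2\kappa}v^{-\gamma}.
$$
As $I_l$ is regular, \eqref{b3} gives
$$
\bar A'_u=-\frac1\mu\int_0^\mu\varphi_l(v)^3\,dv+O(\mu^{\kappa/2}r^3)=-U_u^3+O(\mu^{\kappa/2}r^3).
$$
Therefore, on $[0,u_k]$,
\begin{equation}\label{U}
U=K*(b-U^3+E),\qquad|E|\le C\mu^{\kappa/2}r^3 .
\end{equation}
Lemma~\ref{lem:max}(2) gives $|U|^3\le|b|+C\mu^{\kappa/2}r^3$. By Lemma~\ref{lem:max}(1) and \eqref{zetaPhi},
$$
|\zeta_k|\le\sqrt2\,(10^{-4}+C\mu^{\kappa/2})^{1/3}r+C\mu^{2\kappa}r\le r/8 .
$$
This closes the induction, and (1) follows from Lemma~\ref{lem:exact}.

(2). Put $\bar\varphi_k=\overline\Psi_{I_{k-1}}[\varphi_{k-1}]+\zeta_k\in\frac12\overline B_\mu$, and define $\bar\varphi_k^\sharp$ likewise. By \eqref{bar}, replacing $\varphi_k$ by $\bar\varphi_k$ changes $A_{I_k}$ and $\overline\Psi_{I_k}$ by $o(1)$. Suppose that, on $\Omega_\mu\cap\Omega_\mu^\sharp$ and in probability, $A-A^\sharp\to0$ on $[0,u_k]$ and $\bar\varphi_k-\bar\varphi_k^\sharp\to0$ in the norm of $\overline B_\mu$. This holds for $k=0$ by \eqref{zeta}. Proposition~\ref{prop:comp} and Cauchy's estimate show that $A-A^\sharp\to0$ on $I_k$, and that $\overline\Psi_{I_k}[\varphi_k]-\overline\Psi{}^\sharp_{I_k}[\varphi^\sharp_k]\to0$. By \eqref{zeta}, also $\zeta_{k+1}-\zeta_{k+1}^\sharp\to0$. So the hypothesis holds for $k+1$, and (2) follows after $L/\mu$ steps.
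\end{proof}

\section{Critical Fluctuations for the Mean-Field Limit}\label{sec:proofs}

In this section we prove the four theorems. Constants may now depend on $h$, $\phi$ and the horizon $L$.

\subsection{The renormalized equation}

\begin{proof}[Proof of Theorem~\ref{thm:eq}]
Equation \eqref{reg} has a unique local solution for any value of $C_\delta$. Put $Y_t=\int_0^tK(\delta+t-s)\,dW_s$. The kernel $K(\delta+\cdot)$ is completely monotone, and hence of positive type, so
$$
\int_0^t(X^\delta-Y)\big(b+C_\delta X^\delta-(X^\delta)^3\big)\,ds\ge0 .
$$
This bounds $\int_0^t(X^\delta)^4ds$, and then $X^\delta$, on bounded intervals. So the solution is global.

For small $\delta$, take the dyadic number $\eps\in(\delta/2,\delta]$, the kernel $R=K(\delta+\cdot)$, the Brownian noise $W$, and $g=f^\circ=0$. These data form a system in case (S). Choose a tuned odd $P$ by Proposition~\ref{prop:tune}, and set $C_\delta=-\sum_\nu P_{\nu,1}$. Then \eqref{reg} is equation \eqref{eq} with input $b\int_0^zR$.

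Any two sequences $\delta,\delta^\sharp\to0$ give coupled convergent sequences of systems. By Proposition~\ref{prop:global}(2) and \eqref{Omega}, the drifts
$$
A^\delta=\int_0^\cdot\big(C_\delta X^\delta-(X^\delta)^3\big)\,ds
$$
form a Cauchy family in probability on every interval $[0,L]$. Their limit $A^b$ is continuous and adapted. By Proposition~\ref{prop:global}(1), with probability tending to one as $\mu\to0$, it oscillates by at most $6\nu^\beta$ on all dyadic intervals in $[0,L]$ of length $\nu\le\mu$. So $A^b$ is locally H\"older continuous of order $\beta>1/2$. Finally,
$$
\int_0^tX^\delta_s\,ds=\int_0^tK(\delta+t-s)(W_s+bs+A^\delta_s)\,ds\to\mathcal V^b_t
$$
locally uniformly in probability.
\end{proof}

\subsection{The singular and Gaussian regimes}

Take the dyadic number $\eps\in(1/(2T),1/T]$. In case (G), choose $\kappa$ so small that $T^\kappa\le N^{1/30}$ for large $N$, and set $\lambda=N^{-1}T^{14\kappa}\le N^{-1/2}$. In case (S), the bound $T^\kappa\le N^{1/30}$ follows from \eqref{T}. For parameters $(y,w,\rho)$, define
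\begin{equation}\label{fg}
g(z)=\frac{\rho_*}{\phi(y+w\sigma z)}-1,\qquad f(z)=F_N(z)(1+g(z)).
\end{equation}
Let $\tau$ be the inverse of the function $u(\cdot)$ in \eqref{resc}. Then $X^N\circ\tau$ solves \eqref{eq} with $R=R_N$, $W=W^N$ and input $0$. The next lemma shows that the three parameters can produce any counterterms.

\begin{lem}\label{lem:param}
Assume (A.1)--(A.3), and suppose that $\phi$ is a polynomial near $y_*$. For large $N$, there is a continuous map $P\mapsto(y,w,\rho)$ on $\mathcal P$, with values within $O(N^{-1/3})$ of $(y_*,w_*,\rho_*)$, such that $R_N$, $W^N$ and \eqref{fg} form a convergent sequence of systems.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:R}, the bound in (B.1) holds when $\re z+\eps$ is below a constant depending on $h$, since the factor $(\re z+\eps)^{-\kappa}$ then absorbs $C$. For the remaining $\re z\le1$, it holds for large $N$ because $|R_N^{(i)}(z)|\le|R_N^{(i)}(\re z)|$ and $R_N^{(i)}\to K^{(i)}$. Condition (B.2) is \eqref{Wmom}.

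To check (B.3), put $\widehat F(\xi)=\rho_*F(\xi)/\phi(y+w\xi)$, so that $f(z)=c_h^{-1}T^\alpha\sigma^{-1}\widehat F(\sigma z)$. We have
$$
\big(F(0),F'(0),F''(0)\big)=\big(\phi(y)-\rho,\ w\phi'(y)-1,\ w^2\phi''(y)\big).
$$
At the critical parameters, this map of $(y,w,\rho)$ vanishes, and its differential is invertible by (A.3). By Leibniz's rule, the same is true of $(\widehat F(0),\widehat F'(0),\widehat F''(0))$. So these three numbers can be given any small values, by a change of the parameters of the same order that depends smoothly on those values.

We require the Taylor polynomial of $f$ of degree $2$ to equal $-\sum_\nu P_\nu$. Put
$$
\ell=\sigma\eps^{-\gamma}\asymp N^{-1/2}T^{4\kappa},\qquad\Lambda=T^\alpha\sigma^{-1}\ell^3\asymp N^{-1}T^{1/2+12\kappa}.
$$
Then $\lambda\eps^{\beta-1}\asymp\Lambda$ in case (S), and $\lambda\eps^{\beta-1}\asymp T^{2\kappa}\Lambda$ in case (G). By \eqref{box} and \eqref{exp},
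$$
\Big|\sum_\nu P_{\nu,k}\Big|\le C\lambda\eps^{\beta+\kappa-1+k\gamma}\le CT^\kappa\Lambda\eps^{k\gamma}.
$$
The required value of $\widehat F^{(k)}(0)$, $k\le2$, is therefore $O(T^\kappa\ell^{3-k})=O(N^{-1/3})$. This defines the parameters.

On the disc $|z|<3\eps^{-\gamma}$ we have $|\sigma z|<3\ell$, so $g=O(N^{-1/3})$. Since $N^{-1/3}\le T^{-10\kappa}$, this gives $|g|\le\eta$ for large $N$. On the same disc,
$$
f(z)+\sum_\nu P_\nu(z)=\frac{T^\alpha\sigma^2}{c_h}\Big(\frac{w_*^3\phi'''(y_*)}6+O(N^{-1/3})\Big)z^3 .
$$
In case (S), this equals $-z^3(1+O(N^{-1/3}))$ by \eqref{V} and \eqref{T}. In case (G), it is $O(\Lambda)$, whereas $\lambda\eps^{\beta+\kappa-1}\asymp T^\kappa\Lambda$. In both cases $f^\circ$ satisfies (B.3) for large $N$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:sing} and \ref{thm:gauss}]
Suppose first that $\phi$ is a polynomial near $y_*$. Let $(y_N,w_N,\rho_N)$ be the parameters that Lemma~\ref{lem:param} assigns to a tuned $P$. Lowering $\rho_N$ by $b\sqrt{\rho_*/(NT)}$ adds the constant $b$ to $F_N$. In \eqref{eq}, this amounts to the input $b\int_0^zR_N$. In case (G) we take $b=0$.

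Apply Proposition~\ref{prop:global} on $[0,L+1]$, with $\mu$ small. By pathwise uniqueness for \eqref{resc}, the solution constructed on $\Omega_\mu$ is $X^N\circ\tau$. Hence, on $\Omega_\mu$,
\begin{equation}\label{ident}
\Sigma^N_{\tau_u}=A_u+W^N_u+b\tau_u,\qquad|\tau_u-u|\le\eta u .
\end{equation}
Moreover $|\sigma X^N|\le2\ell$ on $\Omega_\mu$. This bound does not involve $\mu$, so \eqref{Omega} gives
\begin{equation}\label{stay}
\PP\Big(\sup_{t\le TL}|y+w\xi^N_t-y_*|\le CN^{-1/3}\Big)\to1 .
\end{equation}

In case (G), $\|A\|=O(\lambda)\to0$ on $\Omega_\mu$. By \eqref{ident} and \eqref{Omega}, $\Sigma^N\Rightarrow W$. Then \eqref{VN} and Lemma~\ref{lem:R} give $V^N\Rightarrow K*W$, which is the process in Theorem~\ref{thm:gauss}.

In case (S), we compare with \eqref{reg} for $\delta=1/T$. For a fixed $\nu$, Skorokhod's theorem couples $W^N$ on $[0,\nu]$ with a Brownian motion so that their uniform distance tends to $0$. Repeat this coupling independently on the successive blocks of length $\nu$, and let $\nu=\nu_N\to0$ slowly enough. The two sequences are then coupled in the sense of Section~\ref{sec:RG}. By Proposition~\ref{prop:global}(2), \eqref{Omega}, \eqref{ident} and the proof of Theorem~\ref{thm:eq},
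$$
\Sigma^N\Rightarrow(W_t+bt+A^b_t)_{t\ge0}.
$$
Now \eqref{VN} and Lemma~\ref{lem:R} give $V^N\Rightarrow\mathcal V^b$.

Finally, consider a general $\phi$. Choose $m$ with $T=O(N^m)$, and an integer $n\ge3(m+1)$ with $n\ge3$. Let $\widetilde\phi$ be a positive Lipschitz function that agrees near $y_*$ with the Taylor polynomial of $\phi$ of degree $n$. Choose the parameters for $\widetilde\phi$, and drive the two networks \eqref{model} by the same $\pi^i$. As long as they agree and the bound in \eqref{stay} holds, they separate at rate $O(N^{1-(n+1)/3})$. So they agree on $[0,TL]$ with probability tending to one, and they have the same limit.
\end{proof}

\subsection{The classical regime}

\begin{proof}[Proof of Theorem~\ref{thm:short}]
The process $Y_t=\int_0^tK(t-s)\,dW_s$ is continuous, since $\alpha>1/2$. Equation \eqref{classical} has a unique local solution by contraction. Lemma~\ref{lem:max}(2), applied to $X-Y$, shows that it is global. By \eqref{T} and Taylor's formula, $\sigma\to0$ and $F_N(z)\to b+az-z^3$ locally uniformly.

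We may assume that $W^N\to W$ locally uniformly, almost surely. Fix $c\in(1-\alpha,1/2)$. By \eqref{Wmom} and dyadic chaining, the variables
$$
\Xi_N=\sup_{u,v\le2L}\frac{|W^N_u-W^N_v|}{(|u-v|+1/T)^c}
$$
are tight. Fix $M>1$, and let $\vartheta_N=L\wedge\inf\{t:|X^N_t|>M\}$. Before $\vartheta_N$ we have $u'(t)=1+o(1)$. So $M^N_t:=W^N_{u(t)}$ converges to $W_t$ uniformly on $[0,\vartheta_N]$. Integration by parts gives
$$
\int_{(0,t]}R_N(t-s)\,dM^N_s=R_N(t)M^N_t+\int_0^tR_N'(t-s)(M^N_s-M^N_t)\,ds .
$$
By Lemma~\ref{lem:R}, the terms in which the argument of the kernel is at most $\delta$ contribute at most $C\Xi_N(\delta+1/T)^{\alpha-1+c}$. The remaining terms converge uniformly. Hence this integral converges to $Y_t$ in probability, uniformly on $[0,\vartheta_N]$.

On the event $\{\sup_{t\le L}|X_t|<M-1\}$, subtracting \eqref{classical} from \eqref{resc} gives
$$
|X^N_t-X_t|\le\epsilon_N+C_M\int_0^t(t-s)^{\alpha-1}|X^N_s-X_s|\,ds,\qquad t\le\vartheta_N,
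$$
where $\epsilon_N\to0$ in probability. By the fractional Gronwall inequality, $\sup_{t\le\vartheta_N}|X^N_t-X_t|\to0$ in probability on this event. In particular, the probability that this event occurs and $\vartheta_N<L$ tends to zero. The theorem follows from \eqref{VN} on letting $M\to\infty$.
\end{proof}

\section{Proofs of the Corollaries}\label{sec:cor}

We first derive the response law from the coarse equation \eqref{U}.

\begin{proof}[Proof of Corollary~\ref{cor:resp}]
We may take $L$ to be an integer. For large $b$, let $\mu$ be the largest dyadic number with $b\le10^{-4}r^3$, where $r=\mu^{-\gamma}$. Then $b\asymp r^3$, and $\mu\to0$ as $b\to\infty$. For small $\delta$, on $\Omega_\mu$, the solution of \eqref{reg} gives a function $U$ that satisfies \eqref{U} on $[0,L]$, with $E=o(b)$. Here and below, the error terms refer to $b\to\infty$ and are uniform in small $\delta$.

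Put $\widetilde U=b^{-1/3}U$. By Lemma~\ref{lem:max}(2), $|\widetilde U|\le1+o(1)$. Convolving \eqref{U} with $s^{-\alpha}/\Gamma(1-\alpha)$ gives
$$
\int_0^L(b-U^3+E)\,ds=O(b^{1/3}).
$$
So $\int_0^L(1-\widetilde U^3)\,ds=o(1)$, and the integrand is at least $-o(1)$. Since $|1-x^3|\ge\frac34|1-x|$ for real $x$, it follows that $\int_0^L|1-\widetilde U|\,ds=o(1)$.

Up to an error that vanishes as $\delta\to0$,
$$
\int_0^tX^\delta_s\,ds=\int_0^tU_s\,ds+\big(K*(W+A-\bar A)\big)_t .
$$
On $\Omega_\mu$ the last term is $O(\mu^{-\kappa})=o(b^{1/3})$. We let $\delta\to0$, then $b\to\infty$, and use \eqref{Omega}.
\end{proof}

The second corollary follows from the symmetry of the network.

\begin{proof}[Proof of Corollary~\ref{cor:mf}]
All components have the same intensity, and it depends only on $\overline Z^N$. So, given $\overline Z^N$, the jumps are assigned to the components independently and uniformly. Conditionally on $\overline Z^N$, the process $Z^{N,i}-\overline Z^N$ is therefore a martingale, and Doob's inequality gives
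$$
\E\Big[\sup_{t\le TL}\big(Z^{N,i}_t-\overline Z^N_t\big)^2\ \Big|\ \overline Z^N\Big]\le4\overline Z^N_{TL}.
$$
Since $V^N_L$ is tight and $\sigma\to0$, the variables $\overline Z^N_{TL}/T$ are tight. Hence the expression in the corollary is, in probability, of order at most
$$
\frac T{(T\sigma)^2}\asymp NT^{-2\alpha}.
$$
Under \eqref{T} this is of order $T^{\alpha-1}$, which tends to $0$ for $\alpha<1$. In the Gaussian regime it tends to $0$ by assumption.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGT} N. H. Bingham, C. M. Goldie and J. L. Teugels, \emph{Regular Variation}, Cambridge University Press, 1987.

\bibitem{BM} P. Br\'emaud and L. Massouli\'e, Stability of nonlinear Hawkes processes, \emph{Ann. Probab.} 24 (1996), 1563--1588.

\bibitem{CMW} A. Chandra, A. Moinat and H. Weber, A priori bounds for the $\Phi^4$ equation in the full sub-critical regime, \emph{Arch. Ration. Mech. Anal.} 247 (2023), 48.

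\bibitem{Da} D. A. Dawson, Critical dynamics and fluctuations for a mean-field model of cooperative behavior, \emph{J. Stat. Phys.} 31 (1983), 29--85.

\bibitem{DFH} S. Delattre, N. Fournier and M. Hoffmann, Hawkes processes on large networks, \emph{Ann. Appl. Probab.} 26 (2016), 216--261.

\bibitem{Du1} P. Duch, Flow equation approach to singular stochastic PDEs, arXiv:2109.11380.

\bibitem{Du2} P. Duch, Renormalization of singular elliptic stochastic PDEs using flow equation, arXiv:2201.05031.

\bibitem{DGR} P. Duch, M. Gubinelli and P. Rinaldi, Parabolic stochastic quantisation of the fractional $\Phi^4_3$ model in the full subcritical regime, arXiv:2303.18112.

\bibitem{EN} R. S. Ellis and C. M. Newman, Limit theorems for sums of dependent random variables occurring in statistical mechanics, \emph{Z. Wahrsch. Verw. Gebiete} 44 (1978), 117--139.

\bibitem{GGZ} F. Gao, Y. Gao and L. Zhu, Fluctuations and moderate deviations for the mean fields of Hawkes processes, arXiv:2307.15903.

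\bibitem{GWZ1} F. Gao, Y. Wang and L. Zhu, Hydrodynamic and stochastic limits of space-time Hawkes processes, arXiv:2610.31604.

\bibitem{GWZ2} F. Gao, Y. Wang and L. Zhu, Fluctuations, moderate and large deviations about hydrodynamic limits of space-time Hawkes processes, arXiv:2611.08339.

\bibitem{GZ} F. Gao and L. Zhu, Some asymptotic results for nonlinear Hawkes processes, \emph{Stochastic Process. Appl.} 128 (2018), 4051--4077.

\bibitem{GK} K. Gaw\k{e}dzki and A. Kupiainen, Massless lattice $\varphi^4_4$ theory: rigorous control of a renormalizable asymptotically free model, \emph{Comm. Math. Phys.} 99 (1985), 197--252.

\bibitem{GMW} P. Grazieschi, K. Matetski and H. Weber, The dynamical Ising--Kac model in 3D converges to $\Phi^4_3$, \emph{Probab. Theory Related Fields} 191 (2025), 671--778.

\bibitem{Ha} M. Hairer, A theory of regularity structures, \emph{Invent. Math.} 198 (2014), 269--504.

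\bibitem{HBB} S. J. Hardiman, N. Bercot and J.-P. Bouchaud, Critical reflexivity in financial markets: a Hawkes process analysis, \emph{Eur. Phys. J. B} 86 (2013), 442.

\bibitem{H} A. G. Hawkes, Spectra of some self-exciting and mutually exciting point processes, \emph{Biometrika} 58 (1971), 83--90.

\bibitem{HS} S. Heesen and W. Stannat, Fluctuation limits for mean-field interacting nonlinear Hawkes processes, \emph{Stochastic Process. Appl.} 139 (2021), 280--297.

\bibitem{JR1} T. Jaisson and M. Rosenbaum, Limit theorems for nearly unstable Hawkes processes, \emph{Ann. Appl. Probab.} 25 (2015), 600--631.

\bibitem{JR2} T. Jaisson and M. Rosenbaum, Rough fractional diffusions as scaling limits of nearly unstable heavy tailed Hawkes processes, \emph{Ann. Appl. Probab.} 26 (2016), 2860--2882.

\bibitem{JuR} P. Jusselin and M. Rosenbaum, No-arbitrage implies power-law market impact and rough volatility, \emph{Math. Finance} 30 (2020), 1309--1336.

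\bibitem{Ku} A. Kupiainen, Renormalization group and stochastic PDEs, \emph{Ann. Henri Poincar\'e} 17 (2016), 497--535.

\bibitem{MW} J.-C. Mourrat and H. Weber, Convergence of the two-dimensional dynamic Ising--Kac model to $\Phi^4_2$, \emph{Comm. Pure Appl. Math.} 70 (2017), 717--812.

\bibitem{SSV} R. L. Schilling, R. Song and Z. Vondra\v{c}ek, \emph{Bernstein Functions: Theory and Applications}, 2nd ed., De Gruyter, 2012.

\bibitem{SX} G. Szymanski and W. Xu, Mean-field limits for nearly unstable Hawkes processes, arXiv:2501.11648.

\end{thebibliography}

\end{document}
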